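\documentclass[11pt,twoside]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calU}{\mathcal{U}}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[A complemented Schur space with the Daugavet property]
{A complemented subspace of $L_1$ with the Schur and the Daugavet property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kadets and Werner found a subspace of $L_1$ with the Schur and the
Daugavet property. We give an explicit subspace of this kind which is,
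in addition, complemented in $L_1$ and uniformly homeomorphic to
$\ell_1$. The homeomorphism and its inverse can come arbitrarily close
to being Lipschitz, and this is optimal. The space can be chosen so
that it does not contain a prescribed Banach space without the
Radon-Nikod\'ym property; in particular there is no smallest space with
the Daugavet property.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{Daugavet property} of a Banach space $X$ is the requirement
that
$$
\|\Id+T\|=1+\|T\|
$$
for all operators $T$ of rank one on $X$. The spaces $C[0,1]$ and
$L_1[0,1]$ are the classical examples. Every space with this property
contains $\ell_1$ \cite{KSSW}, but it is far from $\ell_1$ in the linear
sense: it fails the Radon-Nikod\'ym property \cite{Woj}, and no space
with an unconditional basis contains it \cite{KSSW}.

How much can such a space nevertheless resemble $\ell_1$? Kadets and
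Werner \cite{KW}, refining a construction of Bourgain and Rosenthal
\cite{BR}, obtained a subspace of $L_1$ with the Daugavet property whose
unit ball is precompact in measure. It therefore has the Schur property,
that is, its weakly null sequences are norm null. The ultrapowers of
these spaces were studied further by Rueda Zoca \cite{RZ}, and their
asymptotic convexity by Baudier \cite{Bau} and in \cite{OAI}. The
construction proceeds by adjoining finite-dimensional spaces one after
the other, and it gives no control over projections.

In this paper we strengthen the theorem of Kadets and Werner in three
respects. In Section~2 we define, by a formula, subspaces $E_\lambda$ of
$L_1$ which have the Daugavet property, whose unit balls are precompact
in measure, and which are \textit{complemented} in $L_1$
(Theorem~\ref{main}). In Section~3 we show that they are
\textit{uniformly homeomorphic to $\ell_1$}. In fact, for a nonincreasing
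function $\psi\ge1$ there is a bijection between $E_\lambda$ and $\ell_1$
with modulus of continuity $O(t\psi(t))$ in both directions if and only
if $\psi$ is unbounded (Corollary~\ref{sharp}). In Section~4 we prove
that the parameter $\lambda$ can be chosen so that $E_\lambda$
\textit{avoids any given space without the Radon-Nikod\'ym property}
(Theorem~\ref{avoid}). We also sharpen the result of \cite{KW} on
ultrapowers there.

The space $E_\lambda$ is isomorphic to neither $\ell_1$ nor $L_1$. So our
results touch on the uniform classification of $\ell_1$, listed as open
in \cite[Table~1]{GLZ}, and on the classification of the complemented
subspaces of $L_1$. The latter are the subject of a recent preprint of
Acuaviva \cite{Acu}, which we know only through its citation in
\cite{Nas}. We have not been able to compare the constructions, and we
claim no priority for the mere existence of a complemented Schur
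subspace without the Radon-Nikod\'ym property. Our concern is the
Daugavet property.

All spaces are real, and $B(X)$ and $S(X)$ stand for the closed unit ball
and the unit sphere of $X$. We shall verify the Daugavet property by
means of the following criterion \cite[Section~2]{KSSW}.

\begin{lemma}\label{slice}
A Banach space $X$ has the Daugavet property if and only if for all
$x\in S(X)$, $x^*\in S(X^*)$ and $\eps>0$ there is $y\in B(X)$ with
$x^*(y)>1-\eps$ and $\|x+y\|>2-\eps$.
\end{lemma}

\section{A Besov space on the Cantor group}

Our example is a real interpolation space between $L_1$ and the domain of
the generator of a semigroup. It is classical that such spaces can be
described by resolvents and that Besov spaces are retracts of
vector-valued sequence spaces; see \cite{Tri}. We shall prove what we
need of this. From \cite{BR} and \cite{KW} we take the idea of
multiplying a function by independent densities that are concentrated on
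small sets.

Let $\Delta=\{-1,1\}^\N$ carry its Haar probability $\mu$, and write
$L_1=L_1(\Delta,\mu)$. Convergence in measure is given by the metric
$$
d(f,g)=\int\min\{1,|f-g|\}\,d\mu .
$$
Let $r_n$ be the coordinate functions and $w_F=\prod_{n\in F}r_n$, for
finite $F\subset\N$, the Walsh functions. Their linear span $\calP$
consists of the functions that depend on finitely many coordinates. For
$N\ge0$ we denote by $\Ex_N$ the conditional expectation with respect to
the first $N$ coordinates. Finally, $\tau_b(s)=\max\{-b,\min\{s,b\}\}$ is
the truncation at height $b\ge0$.

\begin{definition}
A nondecreasing unbounded sequence $\lambda=(\lambda_n)$ of positive
integers is \textit{admissible} if $\sum_n e^{-t\lambda_n}=\infty$ for
every $t>0$.
\end{definition}

For instance, $\lambda_n=\lceil\log\log(n+2)\rceil$ is admissible. The
unboundedness will yield the Schur property, and the divergence of the
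series will yield the Daugavet property.

Fix an admissible $\lambda$. Put
$D_nf(\omega)=\frac12(f(\omega)-f(\omega^{(n)}))$, where $\omega^{(n)}$
is $\omega$ with its $n$-th sign changed; $D_n$ is an orthogonal
projection in $L_2$. Define $A=\sum_n\lambda_nD_n$ on $\calP$, so that
$Aw_F=(\sum_{n\in F}\lambda_n)w_F$. On functions of the first $N$
coordinates, $e^{-tA}$ is the convolution with the probability density
$\prod_{n\le N}(1+e^{-t\lambda_n}r_n)$. Therefore the resolvents
$$
R_k=(\Id+4^{-k}A)^{-1}=\int_0^\infty 4^ke^{-4^kt}e^{-tA}\,dt
\qquad(k\ge1)
$$
extend to contractions on $L_1$. They commute with each other and with
the $\Ex_N$. Testing on Walsh functions, one sees that for $k,m\ge1$
\begin{align}
(\Id-R_k)R_m&=4^{m-k}R_k(\Id-R_m),\label{res1}\\
R_{k+1}-R_k&=\tfrac34R_{k+1}(\Id-R_k),\label{res2}
\end{align}
and that $AR_k=4^k(\Id-R_k)$ on $\calP$.

Let $L$ be the space of sequences $x=(x_k)_{k\ge0}$ in $L_1$ with
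$\|x\|=\sum_k\|x_k\|<\infty$. If $\{0,1,\dots\}\times\Delta$ is given the
probability $\sum_k2^{-k-1}\delta_k\otimes\mu$, then
$x\mapsto(2^{k+1}x_k)$ identifies $L$ with the $L_1$-space of a separable
nonatomic probability. Thus $L$ is isometric to $L_1$, and convergence in
measure in $L$ means convergence in measure of every coordinate. Put
$$
J_0=\Id,\qquad J_k=2^k(\Id-R_k)\quad(k\ge1),\qquad Jf=(J_kf)_{k\ge0}.
$$
The space we are going to study is
$$
E=E_\lambda=\{x\in L: x_k=J_kx_0\text{ for all }k\},
$$
a closed subspace of $L$. If $f\in\calP$, then $J_kf=2^{-k}R_kAf$ for
$k\ge1$, so $Jf\in E$. If $x\in E$, then $J\Ex_Nx_0=(\Ex_Nx_k)_k$ has norm
at most $\|x\|$ and tends to $x$. In particular $J(\calP)$ is dense
in~$E$.

The first lemma is a quantitative form of precompactness in measure. Its
proof uses truncations as test functions, as is customary for elliptic
equations with integrable data \cite{BG}.

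\begin{lemma}\label{measure}
Let $m\ge1$ and $N\ge0$ satisfy $\lambda_{N+1}\ge2^{5m+1}$. For every
$x\in B(E)$ and $k\ge0$ there is a function $\zeta$ of the first $N$
coordinates such that $|\zeta|\le2^m$ and
$$
d(x_k,\zeta)\le2^{k+2-m}.
$$
\end{lemma}

\begin{proof}
Put $h=R_mx_k$, $g=\tau_{2^m}\circ h$ and $\zeta=\Ex_Ng$. Since $\zeta$
depends continuously on $x$, we may assume that $x\in J(\calP)$. We have
$x_k-h=2^{-m}J_kx_m$, and hence
$$
\|x_k-h\|\le2^{k+1-m},\qquad\|h\|\le1,\qquad
\|Ah\|=4^m\|x_k-R_mx_k\|\le2\cdot4^m .
$$
By Markov's inequality, $d(h,g)\le\mu\{|h|>2^m\}\le2^{-m}$. A truncation
is nondecreasing and $1$-Lipschitz, so $(D_ng)^2\le D_nh\cdot D_ng$
pointwise. Consequently
$$
\langle Ag,g\rangle=\sum_n\lambda_n\|D_ng\|_2^2
\le\sum_n\lambda_n\langle D_nh,D_ng\rangle
=\langle Ah,g\rangle\le2\cdot8^m .
$$
Every Walsh function occurring in $g-\Ex_Ng$ belongs to an eigenvalue of
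$A$ that is at least $\lambda_{N+1}$. Therefore
$\|g-\zeta\|_2^2\le2\cdot8^m/\lambda_{N+1}\le4^{-m}$. Adding the three
errors gives $d(x_k,\zeta)\le(2^{k+1}+2)2^{-m}\le2^{k+2-m}$.
\end{proof}

Next we need densities that are concentrated on a small set and are
almost annihilated by $A$. The concentration is a finite version of
Kakutani's singularity theorem for product measures.

\begin{lemma}\label{density}
Let $N\in\N$ and $\eta>0$. There are a function $g\ge0$ with $\|g\|=1$
and a set $U\subset\Delta$, both depending only on finitely many
coordinates $n>N$, such that
$$
\|Ag\|\le\eta,\qquad\mu(U)\le\eta,\qquad
\int_{\Delta\setminus U}g\,d\mu\le\eta .
$$
\end{lemma}

\begin{proof}
Put $b=2/\eta$ and $a_n=e^{-b\lambda_n}$. By admissibility there is a
finite set $F\subset\{N+1,N+2,\dots\}$ with
$s:=\sum_{n\in F}a_n^2\ge4/\eta$. Define
$$
p_t=\prod_{n\in F}(1+e^{-t\lambda_n}r_n),\qquad
g=\frac1b\int_0^bp_t\,dt .
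$$
These are probability densities. As $\frac{d}{dt}p_t=-Ap_t$, we get
$Ag=(p_0-p_b)/b$ and so $\|Ag\|\le\eta$.

Let $\xi=\sum_{n\in F}a_nr_n$ and $U=\{\xi\ge s/2\}$. With respect to
$\mu$ the variable $\xi$ has mean $0$ and variance $s$. With respect to
$p_t\,d\mu$, where $0\le t\le b$, the $r_n$, $n\in F$, are independent
with means $e^{-t\lambda_n}\ge a_n$; so $\xi$ has mean at least $s$ and
variance at most $s$. Chebyshev's inequality shows that both $\mu(U)$ and
$\int_{\Delta\setminus U}p_t\,d\mu$ are at most $4/s\le\eta$. It remains
to average over~$t$.
\end{proof}

\begin{thm}\label{main}
For every admissible $\lambda$ the subspace $E=E_\lambda$ of $L$ has the
following properties:
\begin{itemize}
\item[(a)] $E$ has the Daugavet property.
\item[(b)] $B(E)$ is precompact in measure, and $E$ has the Schur
property.
\item[(c)] There is a projection of norm at most $9$ from $L$ onto $E$.
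\end{itemize}
\end{thm}

\begin{proof}
(a) Let $x\in S(E)$, $x^*\in S(E^*)$ and $\eps>0$. Pick $f\in\calP$ such
that $u=Jf$ has norm one and $x^*(u)>1-\eps$. Let $f$, and with it every
$u_k$, depend on the first $N$ coordinates. For $\eta>0$ take $g$ and $U$
from Lemma~\ref{density}. The function $g$ has finitely many translates
in the group $\Delta$, and their average is $\eins$. Translating $g$ and
$U$ does not affect the conclusions of the lemma, so we may assume that
$v=J(fg)$ satisfies $x^*(v)\ge x^*(u)$.

We compare $v$ with $ug=(u_kg)_k\in L$, which has norm one by
independence. If $h$ depends on the first $N$ coordinates, then
$A(hg)=(Ah)g+hAg$. For $h=R_kf$ this gives
$$
(\Id+4^{-k}A)\bigl((R_kf)g\bigr)=fg+4^{-k}(R_kf)Ag .
$$
Applying $R_k$ we obtain, for $k\ge1$,
$$
v_k-u_kg=2^k\bigl((R_kf)g-R_k(fg)\bigr)=2^{-k}R_k\bigl((R_kf)Ag\bigr).
$$
By independence the norm of this function is at most
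$2^{-k}\|f\|\,\|Ag\|\le2^{-k}\eta$. Since $v_0=u_0g$, it follows that
$\|v-ug\|\le\eta$. Estimating separately on $U$ and on its complement, we
find
\begin{align*}
\|x+v\|&\ge\|x\|+\|ug\|-2\|x\chi_U\|-2\|ug\chi_{\Delta\setminus U}\|-\eta\\
&\ge2-3\eta-2\int_U\sum_k|x_k|\,d\mu .
\end{align*}
The last integral tends to $0$ with $\eta$, because $\mu(U)\le\eta$. So
for small $\eta$ the vector $y=v/(1+\eta)\in B(E)$ meets the requirements
of Lemma~\ref{slice}.

(b) As $\lambda$ is unbounded, Lemma~\ref{measure} applies to every $m$
with a suitable $N$, and the functions $\zeta$ it provides lie in a
compact set. Hence $\{x_k:x\in B(E)\}$ is totally bounded for $d$, for
each $k$. By a diagonal argument $B(E)$ is precompact in measure. A
weakly null sequence in $E$ is uniformly integrable, so by Vitali's
theorem it is relatively norm compact. Thus it tends to $0$ in norm.

(c) Let $m\ge1$. We use $\|J_kR_m\|\le2^{k+1}$ for $1\le k\le m$ and
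\eqref{res1} for $k>m$ to get
$$
\sum_{k\ge0}\|J_kR_m\|\le1+\sum_{k=1}^m2^{k+1}+\sum_{k>m}2^{k+1}4^{m-k}
=6\cdot2^m-3 .
$$
So $JR_m$ maps $L_1$ into $E$ with norm at most $6\cdot2^m-3$. Therefore
\begin{equation}\label{proj}
P_\lambda x=JR_1x_0+\frac34\sum_{k\ge1}2^{-k}JR_{k+1}x_k
\end{equation}
defines an operator from $L$ into $E$ of norm at most $9$. Let
$x=Jf\in E$. Then $\|f-R_kf\|\le2^{-k}\|x\|$, and by \eqref{res2}
$$
(P_\lambda x)_0=R_1f+\sum_{k\ge1}(R_{k+1}-R_k)f=f .
$$
An element of $E$ is determined by its coordinate of index $0$, so
$P_\lambda x=x$.
\end{proof}

The constant in (c) cannot be $1$. Indeed, the range of a contractive
projection on $L_1$ is isometric to some $L_1(\nu)$ \cite{Dou}; the Schur
property would make $\nu$ purely atomic, which is incompatible with~(a).
We do not know the best constant.

\section{Uniform homeomorphisms with $\ell_1$}

For a map $\Phi$ between Banach spaces let
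$$
\omega_\Phi(t)=\sup\{\|\Phi(x)-\Phi(y)\|:\|x-y\|\le t\}.
$$
By a \textit{gauge} we mean an unbounded nonincreasing function
$\psi:(0,\infty)\to[1,\infty)$. It may tend to infinity at $0$ as slowly
as we please.

We shall construct a uniformly continuous right inverse of a quotient map
defined on $\ell_1$. That such sections produce homeomorphisms is an idea
of Aharoni and Lindenstrauss \cite{AL}, which Kalton developed in the
uniform category \cite{Kal}.

\begin{lemma}\label{section}
Let $P$ be a projection of $L_1$ onto a subspace $Y\ne\{0\}$ with the
Schur property, and let $\psi$ be a gauge. There are an operator
$q:\ell_1\to Y$ with $\|q\|\le\|P\|$ and a map $\sigma:Y\to\ell_1$ such
that $q\circ\sigma=\Id_Y$ and
$$
\omega_\sigma(t)\le7\|P\|\,t\psi(t)\qquad(t>0).
$$
\end{lemma}

\begin{proof}
Choose $\delta_i>0$ with $\delta_{i+1}\le\delta_i/2$ and
$\psi(\delta_i)\ge i$. For a given $t>0$, at most $\psi(t)$ of these
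numbers are $\ge t$, and the others add up to at most $2t$. Hence
\begin{equation}\label{gauge}
\sum_i\min\{t,\delta_i\}\le3t\psi(t).
\end{equation}
Rearrange $(\delta_i)$ as a double sequence $(\delta_{n,j})_{n,j\ge1}$.

The real functions $\varphi_n=\tau_n-\tau_{n-1}$, $n\ge1$, are
nondecreasing, vanish at $0$, are bounded by $1$ in modulus and add up to
the identity. Thus for $x,y\in L_1$
\begin{equation}\label{layers}
x=\sum_n\varphi_n(x),\qquad
\sum_n\|\varphi_n(x)-\varphi_n(y)\|=\|x-y\| .
\end{equation}
All the vectors $P\varphi_n(x)$ belong to $K=P(B(L_\infty))$. This is a
weakly compact subset of $Y$, and so it is norm compact. For each $n$ we
can therefore select $N(n,1)<N(n,2)<\dots$ such that
$\|z-\Ex_Nz\|\le\delta_{n,j}/2$ whenever $z\in K$ and $N\ge N(n,j)$. Put
$$
V_{n,0}=\Ex_{N(n,1)},\qquad
V_{n,j}=\Ex_{N(n,j+1)}-\Ex_{N(n,j)}\quad(j\ge1).
$$
Then $\sum_{j\ge0}V_{n,j}z=z$, and $\|V_{n,j}z\|\le\delta_{n,j}$ for
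$z\in K$ and $j\ge1$.

The $\ell_1$-sum of the spaces $\Ex_{N(n,j+1)}(L_1)$, $n\ge1$, $j\ge0$, is
isometric to $\ell_1$, and we identify it with $\ell_1$. Define
$$
\sigma(x)=\bigl(V_{n,j}P\varphi_n(x)\bigr)_{n,j},\qquad
q\bigl((z_{n,j})\bigr)=P\Bigl(\sum_{n,j}z_{n,j}\Bigr).
$$
Suppose that $\|x-y\|\le t$. We treat the terms with $j=0$ together by
\eqref{layers}, and the other terms one at a time. In view of
\eqref{gauge} and $\|P\|\ge1$ this gives
$$
\|\sigma(x)-\sigma(y)\|\le\|P\|t+\sum_{n,j\ge1}
\min\{2\|P\|t,2\delta_{n,j}\}\le7\|P\|\,t\psi(t).
$$
As $\sigma(0)=0$, the estimate also shows that $\sigma$ takes its values
in $\ell_1$. Finally, $q\sigma(x)=P\sum_nP\varphi_n(x)=x$ for $x\in Y$.
\end{proof}

\begin{thm}\label{unif}
For an infinite-dimensional complemented subspace $Y$ of $L_1$ these
conditions are equivalent:
\begin{itemize}
\item[(i)] $Y$ has the Schur property.
\item[(ii)] There is a constant $C$ such that for every gauge $\psi$ some
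bijection $\Phi:Y\to\ell_1$ satisfies
\begin{equation}\label{moduli}
\max\{\omega_\Phi(t),\omega_{\Phi^{-1}}(t)\}\le Ct\psi(t)\qquad(t>0).
\end{equation}
\item[(iii)] $Y$ is uniformly homeomorphic to $\ell_1$.
\end{itemize}
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii). We imitate Pe\l czy\'nski's decomposition method;
all direct sums are $\ell_1$-sums. Let $p$ be the norm of a projection
onto $Y$. The space $\tilde Y=\ell_1(Y)$ has the Schur property and is the
range of a projection of norm $p$ on $\ell_1(L_1)$, which is isometric to
$L_1$. Apply Lemma~\ref{section} to $\tilde Y$ and the gauge $\sqrt\psi$,
and let $H=\ker q$. The map
$$
\Theta:\ell_1\to\tilde Y\oplus H,\qquad\Theta(a)=(qa,\,a-\sigma(qa)),
$$
is a bijection with inverse $(y,h)\mapsto\sigma(y)+h$. The moduli of
$\Theta$ and $\Theta^{-1}$ are at most $9p^2t\sqrt{\psi(t)}$.

Being a nonreflexive subspace of $L_1$, $Y$ contains a complemented copy
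of $\ell_1$ \cite{KP}; so it is isomorphic to $Y\oplus\ell_1$. Let $\Phi$
be the composition
$$
Y\longrightarrow Y\oplus\ell_1
\xrightarrow{\ \Id\oplus\Theta\ }Y\oplus\tilde Y\oplus H
\longrightarrow\tilde Y\oplus H
\xrightarrow{\ \Theta^{-1}\ }\ell_1 ,
$$
in which the first arrow is a fixed isomorphism and the third is the
obvious isometry. Since $\psi\ge1$ is nonincreasing, the composition of
two maps with moduli at most $C_it\sqrt{\psi(t)}$, where $C_1,C_2\ge1$,
has modulus at most $C_1C_2t\psi(t)$. This yields \eqref{moduli} with a
constant that does not depend on~$\psi$.

(ii) $\Rightarrow$ (iii). Take a gauge with $t\psi(t)\to0$ as $t\to0$.

(iii) $\Rightarrow$ (i). If $Y$ fails the Schur property, a projection
onto $Y$ is not a Dunford-Pettis operator. Every such operator on $L_1$
fixes a copy of $\ell_2$ \cite{Bou}, so $Y$ contains $\ell_2$. A uniform
homeomorphism between Banach spaces is bi-Lipschitz for large distances.
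But $\ell_2$ admits no embedding into $\ell_1$ that is bi-Lipschitz for
large distances \cite[Section~3.2]{GLZ}.
\end{proof}

\begin{cor}\label{sharp}
Each space $E_\lambda$ has the Daugavet property and is uniformly
homeomorphic to $\ell_1$. More precisely, let
$\psi:(0,\infty)\to[1,\infty)$ be nonincreasing. A bijection
$\Phi:E_\lambda\to\ell_1$ satisfying \eqref{moduli} for some $C$ exists if
and only if $\psi$ is unbounded. For bounded $\psi$ no space with the
Daugavet property admits such a bijection.
\end{cor}

\begin{proof}
For unbounded $\psi$ combine Theorems~\ref{main} and~\ref{unif}. For
bounded $\psi$ the map $\Phi$ is bi-Lipschitz. A separable space that
embeds bi-Lipschitzly into a space with the Radon-Nikod\'ym property
embeds linearly into it (see \cite{HM} or \cite[Chapter~7]{BL}). So the
domain of $\Phi$ has the Radon-Nikod\'ym property, and it cannot have the
Daugavet property.
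\end{proof}

\section{Subspaces and ultrapowers}

The example of \cite{KW} shows that a space with the Daugavet property
need not contain $\ell_2$, or any other space that fails the Schur
property. This leaves open whether some space with the Daugavet property,
or at least some space without the Radon-Nikod\'ym property, is contained
in all of them. We now exclude this by letting $\lambda$ make large
jumps.

Let $\Lambda$ be the set of admissible sequences. It is a $G_\delta$
subset of $\N^\N$, hence a Polish space. Every finite nondecreasing
sequence of positive integers has an admissible continuation. Therefore
$\Lambda$ has no isolated points, and for each $\kappa:\N\to\N$ the set
$$
\Lambda_\kappa=\{\lambda\in\Lambda:\lambda_{N+1}\ge\kappa(N)
\text{ for infinitely many }N\}
$$
is a dense $G_\delta$ in $\Lambda$.

\begin{thm}\label{avoid}
For every Banach space $Z$ without the Radon-Nikod\'ym property there is
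$\kappa:\N\to\N$ such that none of the spaces $E_\lambda$,
$\lambda\in\Lambda_\kappa$, contains an isomorphic copy of $Z$.
\end{thm}

\begin{proof}
By Theorem~\ref{main}(b) we may suppose that $Z$ has the Schur property.
There is an operator $W:L_1[0,1]\to Z$ of norm one that has no Bochner
density \cite[Chapter~III]{DU}. Let $\calD_n$ be the partition of $[0,1)$
into dyadic intervals of length $2^{-n}$. The martingale
$$
M_n=\sum_{I\in\calD_n}2^nW(\chi_I)\,\chi_I
$$
has values in $B(Z)$. It is not a Cauchy sequence in $L_1([0,1],Z)$, as
its limit would be a density of $W$. Hence there is $c>0$ such that for
every $n$ some $n'>n$ satisfies
\begin{equation}\label{far}
\int_0^1\|M_{n'}(s)-M_n(s)\|\,ds\ge c .
\end{equation}
Let $H_n$ be the set of functions $h$ with $|h|\le2$ and $\int_Ih=0$ for
all $I\in\calD_n$. Every sequence $h_n\in H_n$ is weakly null in
$L_1[0,1]$, so the Schur property gives $\sup_{h\in H_n}\|Wh\|\to0$. For
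$N\in\N$ we choose $n=n(N)$ with
\begin{equation}\label{small}
\|Wh\|\le4^{-N}\qquad(h\in H_n),
\end{equation}
then $n'=n'(N)>n$ with \eqref{far}, and we put $m=n'+N$ and
$\kappa(N)=2^{5m+1}$.

Let $\lambda\in\Lambda_\kappa$, and let $T:Z\to E_\lambda$ be an operator
with $\|T\|\le1$. From now on $N$ runs through the integers with
$\lambda_{N+1}\ge\kappa(N)$. Using the modulus of the lattice $L$, define
$$
G_N=\int_0^1|T(M_{n'}(s)-M_n(s))|\,ds\in L .
$$
We shall prove that $\|G_N\|\to0$. Since
$\|G_N\|=\int_0^1\|T(M_{n'}(s)-M_n(s))\|\,ds$, it will follow from
\eqref{far} that $T$ is not bounded below.

The elements $\int_0^1|TM_j(s)|\,ds=\sum_{I\in\calD_j}|TW\chi_I|$ increase
with $j$ and lie in $B(L)$. So they have a supremum $w\in L$, and
$0\le G_N\le2w$. By dominated convergence it is enough to show that for
each fixed $k$ the $k$-th coordinate $G_{N,k}$ tends to $0$ in measure.

For $I\in\calD_{n'}$ let $z_I$ be the $k$-th coordinate of the value of
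$T(M_{n'}-M_n)$ on $I$. This value has norm at most $2$, so
Lemma~\ref{measure} provides a function $\zeta_I$ of the first $N$
coordinates with $d(z_I,\zeta_I)\le2^{k+3-m}$. With $\eps_I=\sign\zeta_I$
we have $|z_I|\le\eps_Iz_I+2|z_I-\zeta_I|$. Therefore
$G_{N,k}=2^{-n'}\sum_I|z_I|\le|a|+b$, where
$$
a=2^{-n'}\sum_{I\in\calD_{n'}}\eps_Iz_I,\qquad
b=\sum_{I\in\calD_{n'}}|z_I-\zeta_I| .
$$
Clearly $d(b,0)\le2^{n'}2^{k+3-m}=2^{k+3-N}$. To estimate $a$, consider
one of the $2^N$ subsets of $\Delta$ obtained by fixing the first $N$
coordinates. There the $\eps_I$ are constants. With these constants put
$e=\sum_I\eps_I\chi_I$, and let $e'$ be the conditional expectation of $e$
with respect to $\calD_n$. On our subset $a$ agrees with the $k$-th
coordinate of
$$
T\int_0^1e(s)\bigl(M_{n'}(s)-M_n(s)\bigr)\,ds=TW(e-e').
$$
As $e-e'\in H_n$, \eqref{small} shows that the integral of $|a|$ over the
subset is at most $4^{-N}$. Thus $\|a\|\le2^{-N}$, and
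$d(G_{N,k},0)\le2^{-N}+2^{k+3-N}\to0$.
\end{proof}

\begin{cor}\label{minimal}\mbox{}
\begin{itemize}
\item[(a)] A Banach space that embeds into every space with the Daugavet
property has the Radon-Nikod\'ym property.
\item[(b)] Given countably many spaces with the Daugavet property, there
is an $E_\lambda$ that contains none of them.
\item[(c)] There are continuum many spaces $E_\lambda$ none of which
embeds into another.
\end{itemize}
\end{cor}

\begin{proof}
Parts (a) and (b) follow from Theorem~\ref{avoid} and Baire's theorem.
For (c) let $\mathcal R$ be the set of pairs
$(\lambda,\lambda')\in\Lambda^2$ such that $E_\lambda$ embeds into
$E_{\lambda'}$, and write $J^\lambda$ for the map $J$ built from $\lambda$.
A pair belongs to $\mathcal R$ if and only if there are $C\in\N$ and
vectors $y_F\in L$, indexed by the finite subsets of $\N$, such that
$P_{\lambda'}y_F=y_F$ and
$$
\Bigl\|\sum a_FJ^\lambda w_F\Bigr\|\le\Bigl\|\sum a_Fy_F\Bigr\|
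\le C\Bigl\|\sum a_FJ^\lambda w_F\Bigr\|
$$
for all finitely supported $(a_F)$. These conditions are closed in
$(\lambda,\lambda',C,(y_F))$. Indeed, $J^\lambda w_F$ depends on finitely
many terms of $\lambda$; by \eqref{proj} so does $P_\lambda x$ for $x$ in
a dense subset of $L$; and $\|P_\lambda\|\le9$. So $\mathcal R$ is analytic
and has the Baire property. For fixed $\lambda$ its section is meagre by
Theorem~\ref{avoid}, so $\mathcal R$ is meagre by the Kuratowski-Ulam
theorem. Mycielski's theorem now yields a Cantor set in $\Lambda$ no two
distinct points of which form a pair in $\mathcal R$. (For these three
facts see \cite[21.6, 8.41, 19.1]{Kec}.)
\end{proof}

Every subspace of $\ell_1$ embeds into all spaces with the Daugavet
property. We have not been able to decide whether these are the only such
spaces; part~(a) falls short of this.

We finally turn to ultrapowers. It was proved in \cite{KW} that they need
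not inherit the Daugavet property, and Rueda Zoca \cite{RZ} obtained, for
each $\eta>0$, an example in which the unit ball of the ultrapower has a
slice of diameter less than $\eta$. Using an $\ell_1$-sum, as in
\cite{KW}, we obtain a one-dimensional $L$-summand.

\begin{thm}
There is a complemented subspace $X$ of $L_1$ with the Schur and the
Daugavet property, uniformly homeomorphic to $\ell_1$, such that for every
free ultrafilter $\calU$ on $\N$ the ultrapower $X^\calU$ is isometric to
$\mathbb R\oplus_1Y$ for some Banach space $Y$. In particular,
$B(X^\calU)$ has a strongly exposed point.
\end{thm}

\begin{proof}
Fix $\lambda\in\Lambda$. Let $X$ be the $\ell_1$-sum of the spaces $X_j$
that belong to the admissible sequences $(\lambda_n+2^{5j+1})_n$, $j\ge1$.
The Daugavet property passes to $\ell_1$-sums \cite{Woj}, \cite{KSSW}, and
so does the Schur property. By Theorem~\ref{main}(c), $X$ is complemented
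in $\ell_1(L)$, which is isometric to $L_1$. So Theorem~\ref{unif} applies
to~$X$.

Let $\mathbf x\in X^\calU$ be represented by a bounded sequence $(x^j)$,
and let $f_j\in L_1$ be the coordinate of index $0$ of the $X_j$-component
of $x^j$. By Lemma~\ref{measure}, with $N=k=0$ and $m=j$, there are
constants $c_j$ with $d(f_j,c_j)\to0$. They are bounded, because $(f_j)$
is bounded in $L_1$. Hence there is a unique number $c=c(\mathbf x)$ with
$\lim_\calU d(f_j,c)=0$. It does not depend on the representative, and it
is linear in $\mathbf x$.

Let $u^j=J\eins=(\eins,0,0,\dots)\in X_j$ and $\mathbf u=(u^j)$, so that
$\|\mathbf u\|=c(\mathbf u)=1$. The functions $|f_j|-|f_j-c|$ are bounded
by $|c|$ and tend to $|c|$ in measure along $\calU$. Consequently
$$
\|\mathbf x\|-\|\mathbf x-c\,\mathbf u\|
=\lim_\calU\int\bigl(|f_j|-|f_j-c|\bigr)\,d\mu=|c| ,
$$
which says that $X^\calU=\mathbb R\mathbf u\oplus_1\ker c$.
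\end{proof}

\end{document}
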